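\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ev}{{\rm ev}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}

\title[K\"ahler structures on Grassmannians]{On K\"ahler manifolds homeomorphic to Grassmannians}
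\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the theorems of Hirzebruch--Kodaira and Brieskorn on projective spaces and quadrics to all but finitely many Grassmannians of each rank. Let $k\ge 2$ and $n\ge k(k+3)$. We show that a compact K\"ahler manifold homeomorphic to $G(k,n)$ is biholomorphic to it, unless its dimension is even and its canonical bundle is ample. In particular, the odd-dimensional Grassmannians in this range have only one complex structure of K\"ahler type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this paper are defined over $\C$. We write $G=G(k,n)$ for the Grassmannian of $k$-dimensional subspaces of $\C^n$, and we always assume $2\le k\le n/2$. We are concerned with the following

\begin{problem}\label{problem}
Let $Y$ be a compact K\"ahler manifold homeomorphic to $G(k,n)$ whose canonical bundle is not ample. Is $Y$ biholomorphic to $G(k,n)$?
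\end{problem}

For projective spaces, the corresponding statement is the theorem of Hirzebruch and Kodaira \cite{HK57}, and the condition on $K_Y$ was later removed by Yau \cite{Ya77}. For quadrics of dimension at least $3$ it is due to Brieskorn \cite{Br64}. In both cases Riemann--Roch determines the Fano index, and the index determines the manifold (see also \cite{KO73}). As Hwang and Mok point out in \cite{HM98}, no such characterization by line bundles is available for the other irreducible Hermitian symmetric spaces. They prove that these spaces are rigid under K\"ahler deformation, and their proof uses the family to control the lines on the limit.

Three small cases of Problem \ref{problem} follow from these results and from classification. The variety $G(2,4)$ is a quadric. For $G(2,5)$ and $G(2,6)$ one combines the topological invariance of the index and the degree \cite[Theorem 1.5]{OP17} with the lists of del Pezzo and Mukai manifolds (\cite{Fj90}, \cite{Mu89}, \cite{Me99}). We know of no earlier answer for any Grassmannian with $k\ge 3$.

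Our main result is

\begin{theorem}\label{main}
Assume $n\ge k(k+3)$. Let $Y$ be a compact K\"ahler manifold homeomorphic to $G(k,n)$. Then either $Y$ is biholomorphic to $G(k,n)$, or $\dim Y$ is even and $K_Y$ is ample.
\end{theorem}

\begin{corollary}\label{cor}
Assume $n\ge k(k+3)$.
\begin{enumerate}
\item A Fano manifold homeomorphic to $G(k,n)$ is isomorphic to $G(k,n)$.
\item If $k$ is odd and $n$ is even, then a compact K\"ahler manifold homeomorphic to $G(k,n)$ is biholomorphic to $G(k,n)$.
\end{enumerate}
\end{corollary}

Only a small part of the topology enters the proof.

\begin{definition}
A Fano manifold $Y$ is {\it of type $(k,n)$} if there is an isomorphism of graded rings $H^*(G(k,n),\Z)\to H^*(Y,\Z)$ preserving the first Chern class and the rational Pontrjagin classes. A {\it line} on $Y$ is a rational curve of degree one with respect to the ample generator of ${\rm Pic}(Y)$.
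\end{definition}

\begin{theorem}\label{type}
If $n\ge k(k+3)$, then every Fano manifold of type $(k,n)$ is isomorphic to $G(k,n)$.
\end{theorem}

We deduce this in Section \ref{sfinal} from the theorem of Mok \cite{Mo08} and Hong--Hwang \cite{HH08}, which recognizes a Grassmannian by the lines through a general point. For $k\ge3$ the index is too small for bend-and-break to produce any line. So the first step, valid without a bound on $n$, is

\begin{theorem}\label{lines}
Let $Y$ be a Fano manifold of type $(k,n)$. Then the space $\sM=\overline{M}_{0,0}(Y,1)$ of lines on $Y$ is a non-empty reduced local complete intersection of pure dimension $\dim Y+n-3$. The lines of each irreducible component cover $Y$.
\end{theorem}

Most of the paper is devoted to the next statement.

\begin{theorem}\label{segre}
Assume $n\ge k(k+3)$, and let $Y$ be a Fano manifold of type $(k,n)$. Consider the evaluation map to $Y$ from the universal line over an irreducible component of $\sM$.
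\begin{enumerate}
\item Each component of a general fiber is isomorphic to $\PP^{k-1}\times\PP^{n-k-1}$.
\item A general fiber is connected.
\end{enumerate}
\end{theorem}

The idea is as follows. Let $h$ be the ample generator and $N=\dim Y$. We express the relation $h^{N+1}=0$ through the defining relations of the cohomology ring, and take its difference quotient along a family of rational curves. This produces a movable curve class on the family whose relevant intersection numbers depend, up to a common factor, only on the ring. Tested against the relative canonical class, it forces a long extremal ray on the space of lines through a general point. Adjunction theory and the Pontrjagin classes then identify that space.

\begin{remark}
We do not settle Problem \ref{problem} for $n<k(k+3)$, and we do not exclude the second alternative of Theorem \ref{main}. See Section \ref{squestions}.
\end{remark}

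\section{Preliminaries from topology}\label{sprelim}

We set
$$m=n-k,\qquad N=km,\qquad p=n-2.$$
Cohomology has rational coefficients unless stated otherwise, and a class in $H^{2i}$ is said to have degree $i$. The following is the argument of \cite{HK57}; for the Fano case compare \cite[Theorem 1.5]{OP17}.

\begin{proposition}\label{index}
Let $Y$ be a compact K\"ahler manifold homeomorphic to $G$. Then either $Y$ is a Fano manifold of type $(k,n)$, or $N$ is even and $K_Y$ is ample.
\end{proposition}

\begin{proof}
Since $b_2(Y)=1$, the manifold $Y$ is projective. After composing the homeomorphism with complex conjugation on $G$ if necessary, the Pl\"ucker class $h$ is ample on $Y$. Then the orientations agree. The class $c_1 \bmod 2$ and the rational Pontrjagin classes are topological invariants \cite{No65}. Hence $c_1(Y)=(n+2s)h$ for an integer $s$, and
$$\chi(Y,\sO_Y)=\int_Y e^{c_1(Y)/2}\hat A(Y)=\chi(G,\sO_G(s)).$$
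This number is positive, because the odd Betti numbers vanish. So $s\ge0$, or else $s\le -n$ and $N$ is even. In the first case $Y$ is Fano, and $\chi(Y,\sO_Y)=1$ gives $s=0$. In the second case $K_Y$ is ample.
\end{proof}

From now on $Y$ is a Fano manifold of type $(k,n)$, and $H$ denotes the common cohomology ring of $Y$ and $G$. Let $P=\Q[c_1,\dots,c_k]$, where $c_j$ stands for the $j$-th Chern class of the dual tautological subbundle $\sS^*$ on $G$. Thus $h=c_1$. With a variable $t$ of degree one, put
$$S(t)=t^k-c_1t^{k-1}+c_2t^{k-2}-\dots,\qquad t^n=SQ+\sum_{i=0}^{k-1}R_it^i\quad\text{in }P[t].$$
Then $Q=t^m+ht^{m-1}+\cdots$ and $H=P/(R_0,\dots,R_{k-1})$.

For a polynomial $g(t)$ over a $P$-algebra, let $\Res g$ be the coefficient of $t^{k-1}$ in its remainder modulo $S$. Equivalently, it is the sum of the residues of $g/S$. The pairing $\Res(gg')$ is perfect on the free $H$-module
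$$E=H[t]/(S).$$

Let $\pi:U\to M$ be a smooth $\PP^1$-fibration over a projective variety, and let $\ev:U\to Y$ be a morphism of $h$-degree $d>0$ on the fibers. We omit $\ev^*$ from the notation. Put
$$\psi=c_1(\omega_\pi),\qquad \partial=\pi^*\pi_*,\qquad \iota(u)=u+\psi\,\partial u .$$
We have $H^*(U)=H^*(M)\oplus\psi H^*(M)$. The class $\psi^2$ comes from $M$, being the Pontrjagin class of the associated $SO(3)$-bundle. The map $\iota$ fixes $H^*(M)$ and sends $\psi$ to $-\psi$, so it is a ring automorphism. The same decomposition gives
\begin{equation}\label{leibniz}
\partial(uv)=u\,\partial v+v\,\partial u+\psi\,\partial u\,\partial v .
\end{equation}
Applying $\partial$ to the coefficients, we define $s=-\partial S$ and $q=\partial Q$. From $SQ=t^n$ we obtain
\begin{equation}\label{basic}
Sq-sQ=\psi\,sq .
\end{equation}
Let $\theta=\sum_{i<k}\theta_it^i$ be the remainder of $sq$ modulo $S$. It is homogeneous of degree $p$. Finally, put
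$$\Theta=\sum_{i=1}^{N}h^{N+1-i}\,\partial(h^i).$$

\begin{lemma}\label{theta}
There is a homogeneous element $\xi\in E$, depending only on $k$ and $n$, such that for every family as above
$$d\,\Theta=\Res(\xi\theta),\qquad \psi\,\Theta=0 .$$
\end{lemma}

\begin{proof}
We work in the polynomial ring $A=H[\psi,y_2,\dots,y_k]$, where $\psi$ is now a variable, and put $y_1=d$. Define $\partial:P\to A$ by
$$\partial g=\big(g(c_1+\psi y_1,\dots,c_k+\psi y_k)-g(c_1,\dots,c_k)\big)/\psi .$$
It satisfies (\ref{leibniz}), and $s,q,\theta,\Theta$ are defined over $A$ by the same formulas. The homomorphism $A\to H^*(U)$ sending $y_j$ to $\partial c_j$ is compatible with $\partial$, so it kills every $\partial R_i$.

Write $h^{N+1}=\sum r_iR_i$ in $P$ with $r_i$ homogeneous, and define $\xi$ by $\Res(\xi t^i)=hr_i$ for $0\le i<k$. In $A$ we have $h^{N+1}=0$, hence
$$h\,\partial(h^{N+1})=d\sum_{i=0}^Nh^{N+1-i}(h+d\psi)^i=d\,\psi\,\Theta .$$
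This shows $\psi\Theta=0$ on $U$. On the other hand, $R_i=0$ in $A$ and $\sum\partial R_i\,t^i=sQ-Sq+\psi sq$. Therefore
$$h\,\partial(h^{N+1})=\Res(\xi sQ)+\psi\Res(\xi\theta)+\psi h\sum\partial r_i\,\partial R_i .$$
So $\Res(\xi sQ)$ is divisible by $\psi$. As it does not involve $\psi$, it is zero. We cancel $\psi$ in $A$ and pass to $H^*(U)$.
\end{proof}

Suppose that $M$ is smooth. For a class $\gamma$ on $U$ we put
$$\Phi(\gamma)=\ev_*(\gamma\theta)\in E,\qquad \deg\Phi(\gamma)=\deg\gamma+N+p-\dim U .$$
Let subscripts denote the pull-backs under the two projections $U\times_MU\to U$. By Lemma \ref{theta} and base change,
\begin{equation}\label{twoways}
\frac1d\int_Yh^j\Res\big(\xi\,\Phi(\gamma)\big)=\int_U\gamma\,h^j\Theta=\sum_{i=1}^N\int_{U\times_MU}\gamma_1\,h_1^{N+1+j-i}h_2^i .
\end{equation}

\section{Families of Lines: Proof of Theorem \ref{lines}}\label{slines}

Let $d$ be the least degree of a rational curve on $Y$. Every stable map of genus zero and degree $d$ without marked points is a birational map from $\PP^1$ onto its image. So $\overline M_{0,0}(Y,d)$ is a projective scheme, and its universal curve is a smooth $\PP^1$-fibration. Let $M$ be a resolution of any irreducible component, and let $U\to M$ be the induced family. Write $\dim U=N+j$. By deformation theory \cite[II.1]{Kol96},
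$$j\ge nd-2\ge p .$$

By bend-and-break, $U\times_MU\to Y\times Y$ is generically finite onto its image. Hence $(h_1+h_2)^{N+1+j}>0$. All monomials in the nef classes $h_1,h_2$ are non-negative, and $h_1^{N+1}=h_2^{N+1}=0$. Thus the right side of (\ref{twoways}) is positive for $\gamma=1$, and $\Phi(1)\ne0$.

But $\Phi(1)$ has degree $p-j$. We conclude that $j=p$ and $d=1$, and that
\begin{equation}\label{c}
c:=\Phi(1)=\ev_*\theta_0\in H^0(Y)=\Q\quad\text{is not zero}.
\end{equation}
In particular $\ev$ is surjective. Every component of $\sM$ has the expected dimension, so $\sM$ is a local complete intersection. The general member of each component is free, so $\sM$ is generically smooth and hence reduced. This proves Theorem \ref{lines}. \qed

\begin{remark}
Up to sign, $c$ is the contribution of $M$ to the quantum correction of the relation $R_0=0$; compare \cite{ST97}.
\end{remark}

For the rest of the paper we fix a component of $\sM$, its normalization $M^\nu$, and a resolution $M\to M^\nu$ which is an isomorphism over the smooth locus. The universal lines over $\sM$, $M^\nu$ and $M$ are denoted by $\sU$, $U^\nu$ and $U$. On each of them we have the integral classes
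$$a=\partial c_2-h,\qquad b=\psi-a .$$
Then $s=t^{k-1}-(a+h)t^{k-2}+\cdots$, so that
\begin{equation}\label{ress}
\Res s=1,\qquad \Res(ts)=-a .
\end{equation}
We also put $\varpi=h^2-2c_2$. By (\ref{leibniz}),
$$\partial(h^2)=\psi+2h,\qquad \partial\varpi=b-a .$$

\begin{lemma}\label{canonical}
\begin{enumerate}
\item The class $\psi+2h$ is nef, and $\psi$ is ample on every fiber of $\sU\to Y$.
\item On any projective manifold mapping to $\sU$, the line bundle $\omega_{\sU/Y}$ has class $-ka-mb-2h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class $\pi_*(h^2)$ is nef because $h$ is. Let $Z$ be a subvariety of dimension $j$ in a fiber of $\ev$. On $Z$ we have $\psi^j=\partial(h^{j+1})$. This has positive degree, since by bend-and-break the lines parametrized by $Z$ sweep out a variety of dimension $j+1$. Nakai's criterion gives (1).

For (2) we follow \cite{dJS17}. Since $\sM$ has the expected dimension, its obstruction theory \cite{BF97} is its cotangent complex. Thus $\omega_\sM^{-1}$ is the determinant of $R\pi_*\ev^*T_Y-R\pi_*T_\pi$. The first Pontrjagin class gives $\ch_2(T_Y)=h^2+\frac{m-k}2\varpi$, and we have $\partial(h\psi)=-\partial(h^2)$ and $\partial(\psi^2)=0$. By Grothendieck--Riemann--Roch,
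$$-\pi^*K_\sM=\partial\ch_2(T_Y)+\frac n2\,\partial(h^2)=(k+1)(a+h)+(m+1)(b+h).$$
Now use $K_{\sU/Y}=\pi^*K_\sM+\psi+nh$.
\end{proof}

\section{Intersection numbers on the family of lines}\label{snumbers}

Let $x_1,\dots,x_k$ be the formal roots of $S$. Let $\varepsilon\in P[t]/(S)$ be the element with $\varepsilon(x_i)=\prod_{l\ne i}Q(x_l)$. Multiplication by $\varepsilon$ is the adjugate of multiplication by $Q$.

For $g\in P[t]$, we denote by $\tilde g\in\Q[\nu]$ the result of the substitution $t\mapsto1$, $c_j\mapsto\binom\nu j$. Note that $\deg\tilde g\le\deg g$, and that $E$ agrees with $P[t]$ in degrees less than $k$.

\begin{lemma}\label{trace}
Let $D\in E$ be homogeneous of degree less than $k$. If $\Res(\varepsilon D)=0$ in $H$, then $\tilde D=0$.
\end{lemma}

\begin{proof}
We first show that for $g\in P[t]$ homogeneous of degree $n-1$,
\begin{equation}\label{traceformula}
\int_G\Res(\varepsilon g)=\sum_{\nu=1}^k(-1)^{\nu-1}\binom n{k-\nu}\,\tilde g(\nu).
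\end{equation}
We apply Bott's residue formula with the set $\mu_n$ of $n$-th roots of unity as weights. The fixed points are the $k$-element subsets $I\subset\mu_n$. At $I$, the polynomial $S$ has the roots $I$, we have $SQ=t^n-1$, and the Euler class is $\prod_{z\in I}Q(z)$. So the integral is
$$\sum_I\sum_{z\in I}\frac{g(z;I)}{S'(z)Q(z)}=\sum_I\sum_{z\in I}\frac{g(z;I)}{nz^{n-1}}=\sum_Jg(1;\{1\}\cup J),$$
where $J$ runs over the $(k-1)$-element subsets of $\mu_n\setminus\{1\}$.

The summand is a symmetric function of $J$ of degree at most $n-1$, and its value on $u$ variables equal to $1$ is $\tilde g(u+1)$. By linearity, it suffices to treat a monomial symmetric function ${\rm m}_\lambda$ with $|\lambda|\le n-1$. Let $l$ be the length of $\lambda$. Then ${\rm m}_\lambda(1^u)=C\binom ul$ for a constant $C$. The power sums of $\mu_n\setminus\{1\}$ in degrees $1,\dots,n-1$ all equal $-1$, so ${\rm m}_\lambda(\mu_n\setminus\{1\})=C\binom{-1}{l}$. Counting the sets $J$ which contain the variables of a given monomial, we get
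$$\sum_J{\rm m}_\lambda(J)=C(-1)^l\binom{n-1-l}{k-1-l}=C\sum_{u=0}^{k-1}(-1)^u\binom n{k-1-u}\binom ul .$$
The last equality compares the coefficients of $z^{k-1}$ in $(1+z)^n(-z)^l(1+z)^{-l-1}$. This proves (\ref{traceformula}).

Take $g=c_jh^{n-1-j-\deg D}D$ for $j=1,\dots,k$. The left side of (\ref{traceformula}) vanishes, and the resulting linear system for $\tilde D(1),\dots,\tilde D(k)$ is triangular with non-zero diagonal. So $\tilde D$ has $k$ zeros, and its degree is less than $k$.
\end{proof}

\begin{proposition}\label{caps}
We have $\Phi(-a)=ct$. The coefficient of $t^{k-1}$ in $\Phi((-a)^{k-1})$ is $c$. In particular $\ev_*(a\theta_0)=0$, and $a^{k-1}\ne0$ on every component of a general fiber of $\ev:U\to Y$.
\end{proposition}

\begin{proof}
Let $T$ be an endomorphism of a free module over a commutative ring. The complementary minors of $T$ define an endomorphism $\Omega$ of the second exterior power, equal to $\det T\cdot\wedge^2T^{-1}$ when $T$ is invertible. The identity
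$$\Omega(Tu\wedge v)=u\wedge{\rm adj}(T)v$$
holds for invertible $T$, hence for all $T$.

By (\ref{basic}), we have $Qs=-\psi\theta$ in the free $H^{2*}(U)$-module $H^{2*}(U)[t]/(S)$. So $Qs\wedge\theta=0$, and therefore $s\wedge\varepsilon\theta=0$. With (\ref{ress}) this gives
$$\Res(t\varepsilon\theta)=-a\Res(\varepsilon\theta).$$
Multiplying by $(-a)^j$ and applying $\ev_*$, we find $\Res(\varepsilon D_j)=0$, where
$$D_j=\Phi((-a)^{j+1})-t\,\Phi((-a)^j),\qquad \deg D_j=j+1 .$$
By Lemma \ref{trace}, $\tilde D_j=0$ for $j\le k-2$. As $D_0$ is a linear combination of $t$ and $h$, we get $D_0=0$. The value $\tilde D_j(0)$ is the coefficient of $t^{j+1}$ in $D_j$, which gives the second assertion by induction.

Thus $\ev_*(a^{k-1}\theta_{k-1})=\pm c\ne0$. The last assertion follows, since monodromy permutes the components of a general fiber transitively.
\end{proof}

\begin{proposition}\label{slope}
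The curve class $\zeta=h^{p-1}\Theta$ is non-negative on every effective divisor of $U$, and zero on every divisor exceptional over $U^\nu$. Moreover $h\cdot\zeta>0$ and
$$\frac{b\cdot\zeta}{h\cdot\zeta}=\frac{(2n-1)(m-k)}{(n-2)(N+n)} .$$
\end{proposition}

\begin{proof}
Non-negativity follows from the right side of (\ref{twoways}), and $h\cdot\zeta>0$ was shown in Section \ref{slines}. The class $\zeta$ is pulled back from $U^\nu$, so it vanishes on exceptional divisors. Since $\psi\cdot\zeta=0$, formula (\ref{twoways}) and Proposition \ref{caps} give
$$h\cdot\zeta=c\int h^p\Res\xi,\qquad b\cdot\zeta=-a\cdot\zeta=c\int h^{p-1}\Res(t\xi).$$
So the ratio depends only on $k$ and $n$, and we may compute it for $Y=G$.

Put $\alpha_1=h$ and $\alpha_2=\varpi$. For $j=1,2$ define an operator on $H$ by
$$Z_j(\beta)=\ev_*(\partial\alpha_j\,\partial\beta).$$
It lowers degrees by $r=n-j$, and it is the part of quantum multiplication by $\alpha_j$ which comes from lines. Identify $H$ with $\wedge^k(\Q[x]/x^n)$ by the Schubert basis. Multiplication by $h$ is the derivation induced by $x$. By the rim hook rule (\cite{BCF99}, see also \cite[Section 6]{GGI16}), $Z_j$ is $(-1)^{k-1}$ times the derivation induced by $x^i\mapsto x^{i-r}$, negative powers being zero.

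For $r=n-1$ and $r=n-2$, the latter map is proportional to $\Lambda^r$, where $\Lambda x^i=i(n-i)x^{i-1}$. Hence $Z_j$ commutes with the derivation induced by $\Lambda$. This derivation and $h$ generate an action of $\mathfrak{sl}_2$, for which $\Lambda h^i=i(N-i+1)h^{i-1}$.

Put $u_i=\int_Gh^{N+r-i}Z_j(h^i)$ for $r\le i\le N$. Projecting to the $\mathfrak{sl}_2$-module generated by $1$, we obtain
$$(i-r)(N+r-i+1)\,u_i=i(N-i+1)\,u_{i-1}.$$
So $u_i$ is proportional to $\binom ir\binom{N+r-i}r$, and
$$\int_U\partial\alpha_j\,h^{r-1}\Theta=\sum_iu_i=u_N\binom{N+r+1}{2r+1}\Big/\binom Nr=u_N\,\frac{(N+r+1)!\,r!}{N!\,(2r+1)!}.$$
The left side is $h\cdot\zeta$ for $j=1$ and $2b\cdot\zeta$ for $j=2$. Finally,
$$u_N=\int_U\partial\alpha_j\,h^N\partial(h^r)=\deg G\int_{\PP^{k-1}\times\PP^{m-1}}\partial\alpha_j\,(a+b)^{r-1},$$
where $a$ and $b$ are the two hyperplane classes. The value of $u_N$ for $j=2$ is $(m-k)/(n-2)$ times its value for $j=1$. The formula follows.
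\end{proof}

\section{Lines through a General Point: Proof of Theorem \ref{segre}(1)}\label{ssegre}

From now on we assume $n\ge k(k+3)$, that is,
$$m\ge k^2+2k .$$
Let $F$ be a component of the fiber of $\ev:U\to Y$ over a very general point. The lines through this point are free, so $F$ is a projective manifold of dimension $p$, along which $U$ and $\sU$ agree. By Lemma \ref{canonical}, the class $\psi=a+b$ is ample on $F$ and
\begin{equation}\label{KF}
-K_F\equiv ka+mb .
\end{equation}
As $k\ne m$, the integral classes $a$ and $b$ are of type $(1,1)$. We regard them as divisors on $F$.

\begin{proposition}\label{notpsef}
The divisor $-b$ is not pseudo-effective on $F$.
\end{proposition}

\begin{proof}
We use the following semipositivity theorem (\cite{BP08}, \cite[Section 3]{CP19}). Let $U\to Y$ be a surjective morphism of projective manifolds, and let $\Delta$ be a simple normal crossing divisor with rational coefficients in $[0,1)$. If $K_U+\Delta$ is pseudo-effective on the components of a very general fiber, then $K_{U/Y}+\Delta$ is pseudo-effective. (Stein factorization reduces this to the case of connected fibers, since ramification divisors are effective.) By adding a small ample divisor and passing to the limit, we may also take for $\Delta$ any nef class.

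Suppose that $-(m-k)b\equiv K_F+k\psi$ is pseudo-effective. Then $K_{U/Y}+k(\psi+2h)$ is pseudo-effective. Up to divisors exceptional over $U^\nu$, the class $K_{U/Y}$ is the pull-back of $\omega_{\sU/Y}$ minus the conductor, which is effective. Lemma \ref{canonical} and Proposition \ref{slope} therefore give
$$0\le\big((2k-2)h-(m-k)b\big)\cdot\zeta<2\Big(k-1-\frac{(m-k)^2}{N+n}\Big)\,h\cdot\zeta .$$
This is impossible, because
$$(m-k)^2-(k-1)(N+n)=m(m-k^2-2k+1)+k>0 .$$
\end{proof}

The next lemma adapts a vanishing argument of Fujita (\cite{Fj87}, \cite{Fj89}) to Weil divisors.

\begin{lemma}\label{vanishing}
Let $g:V\to W$ be a morphism of projective varieties, with $V$ terminal and $\Q$-factorial. Let $Z$ be a component of maximal dimension $r>0$ of some fiber. Let $D$ be a $g$-ample Weil divisor whose support does not contain $Z$, such that $-D-K_V$ is $g$-nef and $g$-big. If $\mu:\tilde Z\to Z$ is a resolution on which the fractional part of $\mu^*D$ has simple normal crossings, then
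$$\chi(\tilde Z,K_{\tilde Z}+\lceil\mu^*D\rceil)=0 .$$
\end{lemma}

\begin{proof}
By \cite[Theorem 1-2-5, Remark 1-2-6]{KMM87}, we have $R^rg_*\sO_V(-D)=0$. The natural map from $\sO_V(-D)$ to $\mathcal F=\mu_*\sO_{\tilde Z}(-\lceil\mu^*D\rceil)$ is surjective at the generic point of $Z$, and $R^rg_*$ is right exact near $g(Z)$. Hence $H^r(Z,\mathcal F)=0$, and by duality ${\rm Hom}(\mathcal F,\omega_Z)=0$. Since $\mu_*\omega_{\tilde Z}\subset\omega_Z$, the divisor $K_{\tilde Z}+\lceil\mu^*D\rceil$ has no sections. Its higher cohomology vanishes by the Kawamata--Viehweg theorem.
\end{proof}

\begin{proposition}\label{scroll}
There is a morphism $\varphi:F\to B$ onto a normal projective variety of dimension $k-1$ such that $a$ is the pull-back of an ample Cartier divisor. Over a smooth open set $B^\circ$ with complement of codimension at least two, $\varphi$ is a $\PP^{m-1}$-bundle with tautological class $\psi$.
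\end{proposition}

\begin{proof}
We have $K_F+m\psi\equiv(m-k)a$. If $a$ were not nef, the cone theorem would give a rational curve $C$ with $a\cdot C\le-1$ and
$$m+k-1\ge-K_F\cdot C=m\,\psi\cdot C-(m-k)\,a\cdot C\ge 2m-k,$$
contradicting $m\ge2k$. So $a$ is nef. By the base point free theorem, it is the pull-back of an ample Cartier divisor under a contraction $\varphi:F\to B$.

\begin{claim}\label{notbirational}
The morphism $\varphi$ is not birational.
\end{claim}

\begin{proof}
Suppose that it is. Let $Z$ be a component of maximal dimension $r>0$ of a fiber. By Lemma \ref{vanishing}, the polynomial $\chi(K_{\tilde Z}+i\psi)$ of degree $r$ vanishes for $i=1,\dots,m$. So $r\ge m$, and the image $\Sigma\subset B$ of the exceptional locus satisfies
$$\dim\Sigma\le p-1-m=k-3 .$$

Run a minimal model program for $F$ over $B$ \cite{BCHM10}. It ends with a terminal $\Q$-factorial variety $V$, isomorphic to $F$ over $B\setminus\Sigma$, with $K_V$ nef over $B$. On $V$, the divisor $a$ is nef and Cartier. The transform of $b$ is a Weil divisor which is Cartier over $B\setminus\Sigma$, and (\ref{KF}) still holds.

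By Proposition \ref{notpsef}, $K_F+ka\equiv-mb$ is not pseudo-effective. So $K_V+ka$ is not nef. Let $g$ be the contraction of a $(K_V+ka)$-negative extremal ray. This ray is $K_V$-negative, so it is not contracted over $B$. Thus $a$ is $g$-ample, and on the fibers of $g$ we have
$$b\equiv\rho a,\qquad -K_V\equiv(k+m\rho)a$$
with a rational number $\rho>0$.

Let $Z$ now be a component of maximal dimension $r>0$ of a fiber of $g$. Lemma \ref{vanishing} applied to $a,2a,\dots,ka$ gives $r\ge k$. As $Z\to B$ is finite, $Z$ does not lie over $\Sigma$. So we may move $b$ in its linear equivalence class until its support does not contain $Z$. On a suitable resolution, Lemma \ref{vanishing} gives
$$\chi(K_{\tilde Z}+ia+\lceil j\mu^*b\rceil)=0\qquad\text{for integers $i,j$ with } 0<i+j\rho<k+m\rho .$$
Put $\chi_0(u)=\chi(K_{\tilde Z}+ua)$, a polynomial of degree $r$. The fractional part of $j\mu^*b$ lies over $\Sigma$, so $a^{k-2}$ vanishes on each of its components. By Riemann--Roch, for fixed $j$ the Euler characteristic above differs from $\chi_0(i+j\rho)$ by a polynomial in $i$ of degree at most $k-3$.

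Consequently the $(k-2)$-th forward difference of $\chi_0$ vanishes at every number $u=i+j\rho$ with $0<u<2+m\rho$. In particular it vanishes at the $m+1$ points
$$\rho,\ 2\rho,\ \dots,\ m\rho,\ m\rho+1 .$$
But it is a non-zero polynomial of degree $r-k+2\le m$, a contradiction.
\end{proof}

A general fiber of $\varphi$ is therefore a Fano manifold of positive dimension with anticanonical class $m\psi$. By \cite{KO73} its dimension is at least $m-1$, with equality only for $(\PP^{m-1},\sO(1))$. By Proposition \ref{caps}, $\dim B\ge k-1$. Since $p=(m-1)+(k-1)$, equality holds in both places. The fibers of dimension at least $m$ lie over a set of dimension at most $k-3$. Away from it, $\varphi$ is a projective bundle over a smooth base by \cite[Lemma 2.12]{Fj87}.
\end{proof}

To determine $B$ we use all the Pontrjagin classes. Let $\sigma$ be the tautological section of the family of lines over $F$. Then $T_F$ is the quotient of $\pi_*(\ev^*T_Y(-\sigma))$ by $\pi_*(T_\pi(-\sigma))$, and the higher direct images vanish. For a bundle $\mathcal E$ on this family, Grothendieck--Riemann--Roch reads
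$$(1-e^{-\psi})\ch R\pi_*(\mathcal E(-\sigma))=\sigma^*(\iota\ch\mathcal E-\ch\mathcal E).$$
The bundle $\pi_*(T_\pi(-\sigma))$ has Chern character $1+e^\psi$. Hence on $F$ (compare \cite{AC12})
\begin{equation}\label{grr}
\iota\ch(T_Y)=N+(1-e^{-\psi})\big(\ch T_F+1+e^\psi\big).
\end{equation}

Let a bar denote the automorphism which acts as $(-1)^i$ in degree $i$, and put $u=\iota\ch(\sS^*)|_F$. Thus $u$ is the sum of the exponentials of the roots of
$$\iota S|_F=t^k-\psi s .$$
The Pontrjagin classes determine the components of even degree of the Chern character, and $\ch T_G=\ch(\sS^*)(n-\ch\sS)$. So the even part of (\ref{grr}) equals
\begin{equation}\label{even}
\frac n2(u+\bar u)-u\bar u=\frac14\big(n^2-(n-2u)(n-2\bar u)\big).
\end{equation}
Since $a^k=0$ on $F$, we can define
$$s_0=\frac{t^k}{t+a}=\sum_{i<k}(-a)^it^{k-1-i},\qquad u_0=e^b+k-e^{-a}.$$
These are the values of $s$ and $u$ when $Y=G$. Note that $t^k-\psi s_0=(t-b)s_0$.

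\begin{lemma}\label{pontrjagin}
Let $T\subset B^\circ$ be a smooth projective curve or a projective space, and let $F_T=\varphi^{-1}(T)$. Assume that
$$(n-2u)(n-2\bar u)=(n-2u_0)(n-2\bar u_0)\quad\text{on }F_T .$$
Then $s=s_0$ and $(t-b)q=t^m$ on $F_T$. In particular $b^m=0$ on $F_T$.
\end{lemma}

\begin{proof}
On $F$, equation (\ref{basic}) reads $(t^k-\psi s)q=t^ms$. So everything follows from $s=s_0$. For $k=2$ this equality is the definition of $a$, so let $k\ge3$. Let $\eta$ generate $H^2(T)$. The even cohomology of $F_T$ is free over the ring generated by $\eta$, with basis $1,\psi,\dots,\psi^{m-1}$. As $k<m$, it is enough to prove $\psi s=\psi s_0$.

We first work modulo $\eta$. Write $t^k-\psi s=\prod(t-z_i\psi)$ with $z_i\in\C$ and $\sum z_i=1$. In the group ring $\Z[\C]$ put $v=\sum[z_i]$ and $v_0=[1]+(k-1)[0]$, and let a bar denote $[z]\mapsto[-z]$. The element
$$(n-2v)(n-2\bar v)-(n-2v_0)(n-2\bar v_0)$$
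is symmetric. It is supported on $0$ and on at most $1+k+\binom k2$ pairs $\pm z$. By assumption, its moments of order at most $m-1$ vanish. Since $m-1\ge k^2+k+2$, the Vandermonde determinant shows that it is zero. If $e_z$ is the multiplicity of $[z]$ in $v$, the coefficient of $[0]$ gives
$$(n-2e_0)^2+4\sum_{z\ne0}e_z^2=(n-2k+2)^2+4 .$$
This forces $e_0\ge k-1$. Hence $v=v_0$, as required.

Suppose next that $\psi s_0-\psi s\equiv\eta^r\delta(t,\psi)$ modulo $\eta^{r+1}$, where $r\ge1$, $\eta^r\ne0$, and $\delta$ is homogeneous of degree $k-r$. The first order variation of $u$ is $-\eta^r$ times the sum of the residues of
$$\frac{e^t\,\delta(t,\psi)}{t^{k-1}(t-\psi)}\,dt .$$
Substituting $t=\psi\tau$, we obtain modulo $\eta^{r+1}$
$$u=u_0+\eta^r\psi^{-r}g(\psi),\qquad \bar u=\bar u_0+\eta^r\psi^{-r}g(-\psi),\qquad g(x)=\alpha xe^x+\gamma(x).$$
Here $\alpha\in\Q$, the polynomial $\gamma$ has degree less than $k$, and the power series $g$ is divisible by $x^r$. Up to non-zero factors, $\alpha$ and the coefficients of $\gamma$ are the partial fraction coefficients of $\delta(\tau,1)/(\tau^{k-1}(\tau-1))$. Also $g'(0)=0$, because $u$ and $u_0$ both have $\psi$ as their term of degree one.

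Put $n'=n-2k+2$. Our assumption says that
$$g(x)(n'-2e^{-x})+g(-x)(n'-2e^x)$$
vanishes to order at least $m\ge3k$ at $0$. This function is annihilated by the operator $((d/dx)^3-d/dx)^k$, which has order $3k$. So it vanishes identically. Its coefficient of $e^{-x}$ gives $\gamma(x)=-n'\alpha x/2$. Now $g'(0)=0$ and $n'\ne2$ imply $\alpha=0$ and $\gamma=0$. Thus $\delta=0$, and we conclude by induction on $r$.
\end{proof}

Theorem \ref{segre}(1) is contained in the following statement, since a product of projective spaces is rigid under small deformations.

\begin{proposition}\label{product}
We have $F\simeq\PP^{k-1}\times\PP^{m-1}$, with $a$ and $b$ as the hyperplane classes. On $F$ we have $(t+a)s=t^k$ and $(t-b)q=t^m$.
\end{proposition}

\begin{proof}
Let $T\subset B^\circ$ be a smooth projective curve. Write $F_T=\PP(\mathcal V)$ with tautological class $\psi$ and fiber class $\eta$. Put $v=\deg\mathcal V$ and $\kappa=-K_B\cdot T$. On $F_T$,
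$$\ch T_F+1+e^\psi=(m+1)e^\psi+k-1+\eta(\kappa-ve^\psi),$$
and (\ref{KF}) gives $(\kappa-v)\eta=-(m-k)a$. So the even part of (\ref{grr}) is
$$(k-1)(m+1)-1+(m-k+2)\cosh\psi-(m-k)\,a\sinh\psi .$$
This is also the value of (\ref{even}) at $u_0=e^\psi+k-1+a(1-e^\psi)$. By Lemma \ref{pontrjagin}, $(\psi-a)^m=0$ on $F_T$. Hence
$$v=m\,(a\cdot T),\qquad -K_B\cdot T=k\,(a\cdot T).$$

General complete intersection curves lie in $B^\circ$. So on a resolution $\tilde B$ of $B$ we have $H^0(K_{\tilde B}+ia)=0$ for $1\le i\le k-1=\dim B$. By \cite[Theorem 2.2]{Fj89}, a nef and big line bundle with this property is the pull-back of $\sO(1)$ under a birational morphism to projective space. As $a$ is ample on $B$, we get $(B,a)\simeq(\PP^{k-1},\sO(1))$.

Over a general line $T\subset B$, the bundle $\mathcal V$ is ample of rank $m$ and degree $m$, so $\mathcal V\simeq\sO(1)^{\oplus m}$. Thus $F$ is covered by rational curves with $(a,b)$-degree $(1,0)$. It is also covered by the lines in the fibers of $\varphi$, which have degree $(0,1)$. Both families have $\psi$-degree one, so they are unsplit. Their classes are independent, and their anticanonical degrees $k$ and $m$ satisfy $(k-1)+(m-1)=\dim F$. By Occhetta's theorem \cite{Oc06}, two such covering families characterize $\PP^{k-1}\times\PP^{m-1}$.

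The right side of (\ref{grr}) is now the same as for $Y=G$. So Lemma \ref{pontrjagin} applies with $T=B$ and gives the last assertion.
\end{proof}

\section{Connectedness: Proof of Theorem \ref{segre}(2)}\label{sconnected}

We show that the finite part of the Stein factorization of $\ev$ is unramified. For this we first exclude degenerate fibers over a general curve.

\begin{lemma}\label{bundle}
Let $V\to\Gamma$ be a morphism from a normal projective variety onto a smooth curve, with general fiber $\PP^{k-1}\times\PP^{m-1}$, where $2\le k<m$. Assume that there is a relatively ample line bundle $\psi$ restricting to $\sO(1,1)$, and a $\Q$-Cartier class $a$ restricting to $\sO(1,0)$. Then $V$ is the fiber product of a $\PP^{k-1}$-bundle and a $\PP^{m-1}$-bundle over $\Gamma$.
\end{lemma}

\begin{proof}
Put $b=\psi-a$. Let $B_1$ be the normalized closure, in the relative Chow variety, of the family of factors $\{{\rm pt}\}\times\PP^{m-1}$. Let $V_1\to B_1$ be the normalized universal family. Define $V_2\to B_2$ in the same way with the factors $\PP^{k-1}\times\{{\rm pt}\}$.

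An equidimensional polarized family between normal projective varieties whose general fiber is $(\PP^r,\sO(1))$ is a projective bundle (\cite[Proposition 4.10]{AD14}, see also \cite{HN13}). This applies to $V_i\to B_i$ with the polarization $\psi$. Numerically, $a$ comes from $B_1$ on $V_1$, and $b$ comes from $B_2$ on $V_2$. By specialization, any member of the first family meets any member of the second which lies over the same point of $\Gamma$.

Let $T\subset B_2$ be a curve lying over a point of $\Gamma$. The bundle $V_2|_T$ has a multisection which maps into a fixed member of the first family. There $b\equiv\psi$, so $b\cdot T\ge0$. Hence $b$ is nef over $\Gamma$. By symmetry, so is $a$.

Suppose that the birational morphism $V_1\to V$ contracts a curve. Its image in $B_1$ is a curve $T$ with $a\cdot T=0$. The members parametrized by $T$ sweep out an $m$-dimensional subvariety $W$ of a fiber of $V\to\Gamma$, with $a|_W\equiv0$. So $b^m\cdot W=\psi^m\cdot W>0$. But $W$ is a component of a proper intersection of this fiber with $k-2$ divisors in a multiple of $\psi$. As $b$ is nef on the fiber, $b^m\psi^{k-2}$ is positive there. This is absurd, since it vanishes on a general fiber.

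So $V_1\simeq V$, and in the same way $V_2\simeq V$. By Tsen's theorem, $B_2\to\Gamma$ has a section. Its preimage in $V$ is a $\PP^{k-1}$-bundle over $\Gamma$ on which $a$ is relatively ample. This bundle maps finitely and birationally, hence isomorphically, onto $B_1$. Likewise $B_2$ is a $\PP^{m-1}$-bundle. The map $V\to B_1\times_\Gamma B_2$ is finite and birational, so it is an isomorphism.
\end{proof}

Let $C\subset Y$ be a general complete intersection curve, and let $V\subset U^\nu$ be its preimage. By Bertini's theorems, $V$ is normal and irreducible. Let
$$V\to\Gamma\to C$$
be the Stein factorization. By Lemma \ref{canonical}, $\psi$ is relatively ample, and $(m-k)a$ is numerically the class of the line bundle $K_{\sU/Y}+m\psi+2h$. So Lemma \ref{bundle} applies.

Let $\eta$ be the class of a fiber $F$ of $V\to\Gamma$, and write $h=d\eta$. There are rational numbers $\alpha,\beta$ such that
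$$H^{2*}(V)=\Q[a,b,\eta]\big/\big(\eta^2,\ a^k+(d+\alpha)\eta a^{k-1},\ b^m+(d+\beta)\eta b^{m-1}\big).$$
The relative Euler sequences then give
\begin{equation}\label{KV}
K_{V/\Gamma}=-ka-mb-2h-(\alpha+\beta)\eta .
\end{equation}

\begin{lemma}\label{alphabeta}
We have $\alpha=\beta=0$.
\end{lemma}

\begin{proof}
On $V$ we have $S=t^k-ht^{k-1}$ and $Q=t^m+ht^{m-1}$. The relations in $H^{2*}(V)$ say that there are polynomials $\hat s$ and $\hat q$ with
$$S=(t+a)\hat s+\alpha\eta t^{k-1},\qquad Q=(t-b)\hat q-\beta\eta t^{m-1}.$$
By Proposition \ref{product}, we can write
$$s=\hat s+\eta s_1,\qquad q=\hat q+\eta q_1,$$
where $s_1$ and $q_1$ are homogeneous in $t,a,b$, of degrees $k-2$ and $m-2$. Substituting into (\ref{basic}), we obtain in $H^*(F)[t]$
$$\alpha t^{k-1}q+\beta t^{m-1}s+(t-b)s\,q_1-(t+a)q\,s_1=0 .$$
Now set $t=1$, so that $s=(1+a)^{-1}$ and $q=(1-b)^{-1}$ in $H^*(F)=\Q[a,b]/(a^k,b^m)$. Write
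$$s_1=f_0(a)+(1-b)f_1(a)+(1-b)^2f_2(a,b),\qquad \deg f_i\le k-2-i .$$
The equation becomes
$$q_1=\frac{A(a)}{(1-b)^2}+\frac{A_1(a)}{1-b}+(1+a)^2f_2,$$
where
$$A=(1+a)^2f_0-\alpha(1+a),\qquad A_1=(1+a)^2f_1-\beta .$$
We regard $A$ and $A_1$ as polynomials in $a$, of degrees at most $k$ and $k-1$.

The monomials $a^ib^{m-2}$ and $a^ib^{m-1}$ with $1\le i\le k-1$ occur neither in $q_1$ nor in $(1+a)^2f_2$. The coefficient of $b^j$ in the two remaining terms is $(j+1)A+A_1$. So the coefficients of $a,\dots,a^{k-1}$ vanish in both $A$ and $A_1$. In particular $A_1$ is constant, and setting $a=-1$ gives $A_1=-\beta$. The coefficient of $b^{m-1}$ gives $mA(0)=\beta$.

The coefficient of $a^k$ in $A$ is the coefficient of $a^{k-2}$ in $s_1$. To compute it, we evaluate at $t=0$. On $V$ we have $S(0)=0$, hence $\theta_0=s(0)q(0)$ and $a\hat s(0)=0$. By Proposition \ref{caps},
$$0=\int_Va\theta_0=\int_Fa\,s_1|_{t=0}\,b^{m-1}.$$
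So this coefficient vanishes too, and $A$ is constant. Since $A$ is divisible by $1+a$, it is zero. Its derivative at $a=-1$ is $-\alpha$. Hence $\alpha=0$ and $\beta=mA(0)=0$.
\end{proof}

Let $D\ge0$ be the restriction to $V$ of the conductor of $U^\nu\to\sU$, and let $R\ge0$ be the pull-back of the ramification divisor of $\Gamma\to C$. By adjunction and Lemma \ref{canonical},
$$K_{V/\Gamma}+R+D\equiv-ka-mb-2h .$$
Comparing with (\ref{KV}) and Lemma \ref{alphabeta}, we find $R+D\equiv0$. So $\Gamma\to C$ is unramified.

As $C$ is general, the finite part $Y'\to Y$ of the Stein factorization of $U^\nu\to Y$ is unramified in codimension one. It is \'etale by purity of the branch locus. Since $Y$ is Fano, it is simply connected, and $Y'=Y$. This proves Theorem \ref{segre}(2). \qed

\section{Grassmannians: Proof of Theorems \ref{type} and \ref{main}}\label{sfinal}

Let $x\in Y$ be a general point. By Theorem \ref{segre} and Proposition \ref{product},
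$$F=\ev^{-1}(x)\simeq\PP^{k-1}\times\PP^{m-1},\qquad \psi|_F=\sO(1,1).$$
By \cite{Ke02}, all lines through $x$ are immersed at $x$. Taking tangent directions defines a finite morphism $\tau$ from $F$ to the space of one-dimensional subspaces of $T_xY$, with $\tau^*\sO(1)=\psi$. So $\tau$ is the Segre embedding followed by the projectivization of a linear map
$$\lambda:\C^k\otimes\C^m\to T_xY .$$
The images $W_x$ of these maps form a distribution $W$ on an open subset of $Y$.

We use two results of Hwang and Mok (\cite[Section 4]{HM98}, see also \cite[Section 2]{Hw01}). First, $W$ is integrable if the tangent lines to $\tau(F)$ span $\wedge^2W_x$. Second, on a Fano manifold of Picard number one, $W$ is not integrable unless $W_x=T_xY$.

The lines contained in the Segre variety already span
$$\wedge^2(\C^k\otimes\C^m)=({\rm Sym}^2\C^k\otimes\wedge^2\C^m)\oplus(\wedge^2\C^k\otimes{\rm Sym}^2\C^m).$$
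So their images span $\wedge^2W_x$, and $\lambda$ is surjective. As $\dim Y=km$, it is an isomorphism.

Thus the variety of minimal rational tangents $\tau(F)$ at a general point of $Y$ is projectively equivalent to that of $G(k,n)$. By \cite{Mo08} and \cite{HH08}, a Fano manifold of Picard number one with this property is isomorphic to $G(k,n)$. This proves Theorem \ref{type}. Together with Proposition \ref{index}, it gives Theorem \ref{main} and Corollary \ref{cor}. \qed

\section{The remaining cases}\label{squestions}

Sections \ref{sprelim}--\ref{snumbers} hold for all $k$ and $n$. The quadratic bound on $n$ is used in two places. In Proposition \ref{notpsef} it compensates for the term $2h$, which was added to make $\psi$ nef. In Lemma \ref{pontrjagin} it provides enough Pontrjagin classes on $\PP^{m-1}$ to determine the numbers $z_i$. Every other step needs only $n\ge4k$.

\begin{question}
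\begin{enumerate}
\item Is every Fano manifold of type $(k,n)$ isomorphic to $G(k,n)$ also when $n<k(k+3)$?
\item Can a projective manifold with ample canonical bundle be homeomorphic to a Grassmannian of even dimension? For $G(2,4)$ this is a case of Brieskorn's question on quadrics \cite{Br64}.
\end{enumerate}
\end{question}

\begin{thebibliography}{BCHM10}

\bibitem[AC12]{AC12} Araujo, C.; Castravet, A.-M.: \textit{Polarized minimal families of rational curves and higher Fano manifolds}, Amer. J. Math. {\bf 134} (2012) 87--107.

\bibitem[AD14]{AD14} Araujo, C.; Druel, S.: \textit{On codimension 1 del Pezzo foliations on varieties with mild singularities}, Math. Ann. {\bf 360} (2014) 769--798.

\bibitem[BF97]{BF97} Behrend, K.; Fantechi, B.: \textit{The intrinsic normal cone}, Invent. Math. {\bf 128} (1997) 45--88.

\bibitem[BP08]{BP08} Berndtsson, B.; P\u aun, M.: \textit{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. {\bf 145} (2008) 341--378.

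\bibitem[BCF99]{BCF99} Bertram, A.; Ciocan-Fontanine, I.; Fulton, W.: \textit{Quantum multiplication of Schur polynomials}, J. Algebra {\bf 219} (1999) 728--746.

\bibitem[BCHM10]{BCHM10} Birkar, C.; Cascini, P.; Hacon, C. D.; McKernan, J.: \textit{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. {\bf 23} (2010) 405--468.

\bibitem[Br64]{Br64} Brieskorn, E.: \textit{Ein Satz \"uber die komplexen Quadriken}, Math. Ann. {\bf 155} (1964) 184--193.

\bibitem[CP19]{CP19} Campana, F.; P\u aun, M.: \textit{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 129} (2019) 1--49.

\bibitem[dJS17]{dJS17} de Jong, A. J.; Starr, J.: \textit{Divisor classes and the virtual canonical bundle for genus zero maps}, Geometry over nonclosed fields, 97--126, Simons Symp., Springer, 2017.

\bibitem[Fj87]{Fj87} Fujita, T.: \textit{On polarized manifolds whose adjoint bundles are not semipositive}, Adv. Stud. Pure Math. {\bf 10} (1987) 167--178.

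\bibitem[Fj89]{Fj89} Fujita, T.: \textit{Remarks on quasi-polarized varieties}, Nagoya Math. J. {\bf 115} (1989) 105--123.

\bibitem[Fj90]{Fj90} Fujita, T.: \textit{Classification theories of polarized varieties}, London Math. Soc. Lecture Note Ser. {\bf 155}, Cambridge University Press, 1990.

\bibitem[GGI16]{GGI16} Galkin, S.; Golyshev, V.; Iritani, H.: \textit{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. {\bf 165} (2016) 2005--2077.

\bibitem[HK57]{HK57} Hirzebruch, F.; Kodaira, K.: \textit{On the complex projective spaces}, J. Math. Pures Appl. {\bf 36} (1957) 201--216.

\bibitem[HH08]{HH08} Hong, J.; Hwang, J.-M.: \textit{Characterization of the rational homogeneous space associated to a long simple root by its variety of minimal rational tangents}, Adv. Stud. Pure Math. {\bf 50} (2008) 217--236.

\bibitem[HN13]{HN13} H\"oring, A.; Novelli, C.: \textit{Mori contractions of maximal length}, Publ. Res. Inst. Math. Sci. {\bf 49} (2013) 215--228.

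\bibitem[Hw01]{Hw01} Hwang, J.-M.: \textit{Geometry of minimal rational curves on Fano manifolds}, ICTP Lect. Notes {\bf 6} (2001) 335--393.

\bibitem[HM98]{HM98} Hwang, J.-M.; Mok, N.: \textit{Rigidity of irreducible Hermitian symmetric spaces of the compact type under K\"ahler deformation}, Invent. Math. {\bf 131} (1998) 393--418.

\bibitem[KMM87]{KMM87} Kawamata, Y.; Matsuda, K.; Matsuki, K.: \textit{Introduction to the minimal model problem}, Adv. Stud. Pure Math. {\bf 10} (1987) 283--360.

\bibitem[Ke02]{Ke02} Kebekus, S.: \textit{Families of singular rational curves}, J. Algebraic Geom. {\bf 11} (2002) 245--256.

\bibitem[KO73]{KO73} Kobayashi, S.; Ochiai, T.: \textit{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. {\bf 13} (1973) 31--47.

\bibitem[Kol96]{Kol96} Koll\'ar, J.: \textit{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3) {\bf 32}, Springer, 1996.

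\bibitem[Me99]{Me99} Mella, M.: \textit{Existence of good divisors on Mukai varieties}, J. Algebraic Geom. {\bf 8} (1999) 197--206.

\bibitem[Mo08]{Mo08} Mok, N.: \textit{Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents}, AMS/IP Stud. Adv. Math. {\bf 42} (2008) 41--61.

\bibitem[Mu89]{Mu89} Mukai, S.: \textit{Biregular classification of Fano 3-folds and Fano manifolds of coindex 3}, Proc. Nat. Acad. Sci. U.S.A. {\bf 86} (1989) 3000--3002.

\bibitem[No65]{No65} Novikov, S. P.: \textit{Topological invariance of rational classes of Pontrjagin}, Dokl. Akad. Nauk SSSR {\bf 163} (1965) 298--300.

\bibitem[Oc06]{Oc06} Occhetta, G.: \textit{A characterization of products of projective spaces}, Canad. Math. Bull. {\bf 49} (2006) 270--280.

\bibitem[OP17]{OP17} Oguiso, K.; Peternell, Th.: \textit{On the homeomorphism type of smooth projective fourfolds}, arXiv preprint, 2017.

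\bibitem[ST97]{ST97} Siebert, B.; Tian, G.: \textit{On quantum cohomology rings of Fano manifolds and a formula of Vafa and Intriligator}, Asian J. Math. {\bf 1} (1997) 679--695.

\bibitem[Ya77]{Ya77} Yau, S.-T.: \textit{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. {\bf 74} (1977) 1798--1799.

\end{thebibliography}
\end{document}
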